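\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\title{Closed manifolds of negative flag curvature which admit no Riemannian metric of negative curvature.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct closed manifolds which carry a smooth reversible Finsler metric of negative flag curvature and are not homotopy equivalent to any closed Riemannian manifold of negative sectional curvature.
\end{abstract}
{\small\tableofcontents}

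\section{Introduction.}

Much of the theory of negative curvature does not use that the metric is quadratic in the velocities. A closed Finsler manifold of negative flag curvature is covered by a Euclidean space and has an Anosov geodesic flow, and many asymptotic properties of its Riemannian counterparts persist, see e.g.\ \cite{Eg,Fo}. One is led to a basic question: \emph{does every closed manifold with a Finsler metric of negative flag curvature admit a Riemannian metric of negative sectional curvature?}

Let us recall the evidence for a positive answer. For surfaces it follows from uniformisation. A smooth Finsler metric of constant negative flag curvature on a closed manifold is Riemannian, by H.\ Akbar-Zadeh \cite{AZ}. A Berwald metric shares its connection with a Riemannian metric, by Z.\ Szab\'o \cite{Sz}. Hilbert metrics of closed strictly convex projective manifolds formally have curvature $-1$, but they are smooth only if they are Riemannian \cite{Ben}; moreover, the non-hyperbolic examples in \cite{Ka} are Gromov--Thurston manifolds, which are negatively curved in the usual sense.

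Other generalisations of negative or nonpositive curvature are known to produce new manifolds. There are smooth locally CAT(0) manifolds \cite{DJL}, and Riemannian manifolds without conjugate points \cite{OA}, which have no nonpositively curved Riemannian metric. These conditions are not pointwise inequalities for a smooth curvature tensor, and the constructions do not yield a sign of the flag curvature.

In this paper we show that the answer to the question is negative, see Theorem \ref{t:main}. To our knowledge no such example was known. In particular, no averaging procedure which turns Finsler metrics into Riemannian ones, such as the Binet--Legendre construction \cite{MT}, can preserve negative curvature.

The proof combines random walks with Finsler geometry. If the random walks on the links of a two-dimensional complex have second eigenvalue less than $1/2$, then its fundamental group has strong fixed point properties. This is due to A.\ \.Zuk \cite{Zu} and W.\ Ballmann and J.\ \'Swi\c{a}tkowski \cite{BS} for Hilbert spaces, and to M.-T.\ Wang \cite{Wa}, M.\ Gromov \cite{Gr} and H.\ Izeki and S.\ Nayatani \cite{IN} for Hadamard manifolds. We use a variant of their argument exactly at the threshold, where it forbids negative Riemannian curvature but permits flat triangles. Our complex can be thickened to a piece of a locally symmetric space of rank two, and P.\ Ontaneda's hyperbolization \cite{On} closes up this piece.

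It remains to remove the flat planes, which no Riemannian deformation can do. The key statement is Lemma \ref{l:osc}: a Finsler perturbation which oscillates rapidly in the direction variable, in the spirit of Nash's corrugations \cite{Na}, lowers the flag curvature in the \emph{second} order. This works along regular geodesics which leave the piece. The other geodesics are treated in the first order, by duality.

\section{Setting and results.}

\subsection{Finsler manifolds.}

A \emph{Finsler metric} is a function $F\colon TM\to\R_{\ge0}$, positively homogeneous of degree one and smooth off the zero section, such that $g^F_{ij}=\frac12(F^2)_{y^iy^j}$ is positive definite. It is \emph{reversible} if $F(-y)=F(y)$. Its spray and Riemann curvature are, see \cite{Sh},
\begin{equation}\label{e:R}
\begin{aligned}
G^i&=\tfrac14(g^F)^{il}\big((F^2)_{x^jy^l}y^j-(F^2)_{x^l}\big),\\
R^i_l&=2G^i_{x^l}-y^jG^i_{x^jy^l}+2G^jG^i_{y^jy^l}-G^i_{y^j}G^j_{y^l}.
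\end{aligned}
\end{equation}
The \emph{flag curvature} $K_F(v,z)$ is $g^F_v(R_vz,z)$ divided by the squared $g^F_v$-area of $v\wedge z$. It depends smoothly on the $4$-jet of $F^2$ at $v$. For a Riemannian metric it is the sectional curvature.

\subsection{Locally symmetric pieces of rank two.}

Let $Y=SO_0(2,k)/(SO(2)\times SO(k))$, $k\ge3$. We recall some standard facts, see \cite{He}. The tangent space at the origin $o$ is $\mathfrak p=\mathrm{Hom}(\R^2,\R^k)$ with the Hilbert--Schmidt norm. The curvature is nonpositive. It vanishes on the plane spanned by $Z,Z'$ if and only if $[Z,Z']=0$, that is, $Z^TZ'$ and $ZZ'^T$ are symmetric. Such planes are called \emph{flat}. Since the rank is two, a vector which commutes with a flat plane lies in it.

Write the singular values of $v\ne0$ as $|v|\cos\theta$, $|v|\sin\theta$ with $\theta\in[0,\pi/4]$. The function $\theta$ is even and invariant under parallel transport. The vector $v$ is \emph{regular} if $0<\theta<\pi/4$, and \emph{singular} otherwise. For a unit vector $v$ let $\fc_v=v^\perp\cap\ker R_v$. This is the normal space of the level set of $\theta$ in the unit sphere. The union of the geodesics parallel to $\gamma_v$ is totally geodesic and isometric to $\R\times\exp\fc_v$. If $v$ is regular, then $\fc_v$ is spanned by the vertical gradient of $\theta$, a unit vector which we denote by $w_v$.

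A \emph{$Y$-manifold} is a Riemannian manifold $(W,g)$, possibly incomplete, with a normal covering $\widetilde W$ and a local isometry $\widetilde W\to Y$ which is equivariant under a homomorphism of the deck group to $SO_0(2,k)$. We consider the following hypothesis.

\medskip\noindent
$\mathbf H_p$: There is $D$ such that, whenever two geodesic rays of $\widetilde W$ stay at a bounded distance from each other, their images in $Y$ contain two points at distance at most $D$.

\subsection{The main result.}

\begin{thm}\label{t:main}
In every sufficiently large even dimension there is a closed connected manifold $M$ with the following properties.
\begin{enumerate}
\item $M$ carries a smooth reversible Finsler metric of negative flag curvature.
\item $\pi_1(M)$ does not embed in the fundamental group of any closed Riemannian manifold of negative sectional curvature, of any dimension.
\end{enumerate}
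\end{thm}

The Finslerian part of the proof is the following statement.

\begin{thm}\label{t:pert}
Let $W$ be a $Y$-manifold satisfying $\mathbf H_p$, and let $U\subset W$ be compact. Then there are $c>0$ and, for all large $N$, reversible Finsler metrics $F_N$ on $W$ such that
\[
\|F_N^2-g\|_{C^4(SW)}=O(N^{-5}),\qquad K_{F_N}\le -cN^{-14}\ \text{ over }U.
\]
\end{thm}

Our manifolds do carry Riemannian metrics of nonpositive curvature. We do not know whether this is so for every closed manifold of negative flag curvature.

\section{Preliminaries.}

\subsection{Curvature of a perturbed metric.}

Let $W$ be a $Y$-manifold. We extend a function $a$ on the unit tangent bundle $SW$ homogeneously of degree two and put $F^2=g+\varepsilon a$. Denote horizontal and vertical derivatives with respect to $g$ by a bar and a dot. The spray of $F$ differs from that of $g$ by $Q^i=\frac\varepsilon4(g^F)^{il}(a_{|j\cdot l}y^j-a_{|l})$. By \eqref{e:R} in normal coordinates, the Riemann curvatures differ by
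\begin{equation}\label{e:RQ}
2Q^i_{|l}-y^jQ^i_{|j\cdot l}+2Q^jQ^i_{\cdot j\cdot l}-Q^i_{\cdot j}Q^j_{\cdot l}.
\end{equation}
We expand the quadratic form $z\mapsto g_v^F(R^F_vz,z)$ on $v^\perp$ as $\cR_0+\varepsilon\cR'(a)+\varepsilon^2\cR''(a)+\dots$

A \emph{flat pair} is an orthonormal pair $(v,w)$ with $w\in\fc_v$. It is tangent to a totally geodesic flat surface. In Cartesian coordinates on this surface put $X=y\cdot\partial_x$, $H=w\cdot\partial_x$, $V=w\cdot\partial_y$. Thus $X$ is the geodesic vector field, and the only nonzero commutator is $[V,X]=H$.

\begin{lem}\label{l:first}
On flat pairs $\cR'(a)(w,w)=-\frac14La$, where
\[
L=X^2V^2-2XHV+2H^2 .
\]
If $f$ is homogeneous of degree one, then $L(Xf)=X^3V^2f$.
\end{lem}
\begin{proof}
The linear part of $\langle Q,w\rangle$ is $\frac14(XVa-Ha)$, and by \eqref{e:RQ} we have to apply $2H-XV$ to it. The second formula follows from $VX=XV+H$ and $V^2X=XV^2+2HV$.
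\end{proof}

\begin{lem}\label{l:osc}
Let $\alpha_N=\alpha+N^{-1}\alpha^{(1)}+\dots$ be a polynomial in $1/N$ whose coefficients are smooth compactly supported functions of a regular vector $v\in SW$ and of $\tau\in\R/2\pi\Z$. Put $a(v)=N^{-2}\alpha_N(v,N\theta(v))$. Then, with $\tau=N\theta$,
\[
\cR'(a)=-\tfrac14X^2\alpha_{\tau\tau}\;w_v\otimes w_v+O(N^{-1}).
\]
At all $v$ with $X^2\alpha(v,\cdot)=0$ we have $\cR''(a)=\Psi\; w_v\otimes w_v+O(N^{-1})$, where
\[
\Psi=\tfrac18(X\alpha_\tau\, X\alpha_{\tau\tau})_\tau+\tfrac18X\alpha_\tau\, X\alpha_{\tau\tau\tau}-\tfrac1{16}(X\alpha_{\tau\tau})^2 .
\]
The mean of $\Psi$ over $\tau$ equals the mean of $-\frac3{16}(X\alpha_{\tau\tau})^2$.
\end{lem}
\begin{proof}
Horizontal derivatives of $\theta$ vanish, and a vertical derivative acts in the leading order as $Nw_v\,\partial_\tau$. Put $p=\frac\varepsilon2\alpha_\tau$. In the leading order in $N$ we get $g^F=g+p_\tau\,w_v\otimes w_v$ and $Q=N^{-1}qw_v$, where $q=Xp/(2+2p_\tau)$. Since $R_vw_v=0$, formula \eqref{e:RQ} shows that the quadratic form changes by
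\[
(1+p_\tau)\,(-Xq_\tau+2qq_{\tau\tau}-q_\tau^2)\;w_v\otimes w_v ,
\]
up to $O(N^{-1})$ in each order of $\varepsilon$. Now substitute $q=\frac12(1-p_\tau)Xp+O(\varepsilon^3)$. The mean of $\Psi$ is found by integration by parts.
\end{proof}

\subsection{Closing up an expanding end.}

We use Riemannian hyperbolization with one point singularity \cite[Section 11]{On}. In \cite{On} and \cite{Be} it serves to attach cusps, and in \cite{NP} to close up a convex piece, as we do here.

\begin{thm}[Ontaneda]\label{t:ont}
Let $(B,g_B)$ be a closed connected Riemannian manifold which bounds a compact smooth manifold, and suppose that the Whitehead group of $\pi_1(B)$ vanishes. For every $t_*$ there are $t_0\ge t_*$ and a compact Riemannian manifold of negative curvature with boundary $\{t_0\}\times B$, whose metric on a collar $[t_0,t_0+1]\times B$ is $dt^2+\sinh^2(t)\,g_B$.
\end{thm}

The Whitehead group of a torsion-free hyperbolic group vanishes by \cite{BLR}.

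\section{Proof of the main theorem.}

We first prove Theorem \ref{t:pert}. Let $\mathcal Z$ be the compact set of flat pairs over $U$. Let $\cN\subset SW$ be the open set of regular vectors $v$ such that $\gamma_v(t_\pm)\in W\setminus U$ for some $t_-<0<t_+$. Fix a small $r>0$ such that the closed $r$-neighbourhood of $U$ is compact.

\subsection{Trapped and singular directions.}

\begin{lem}\label{l:dual}
There is an even function $a_0\in C_c^\infty(SW)$ such that $La_0>0$ on the compact set $\mathcal B=\{(v,w)\in\mathcal Z\colon v\notin\cN\}$.
\end{lem}
\begin{proof}
Both $L$ and $\mathcal B$ are invariant under $v\mapsto-v$, so we may ignore evenness. If no such function exists, the Hahn--Banach theorem gives a probability measure $\mu$ on $\mathcal B$ with $\int La\,d\mu=0$ for all $a$. If the regular vectors have positive mass, let $\Sigma\subset SW$ be the set of all of them. Otherwise let $\Sigma$ be one of the submanifolds $\{\theta=0\}$, $\{\theta=\pi/4\}$ which has positive mass. Denote by $\mu_\Sigma$ the restriction of $\mu$ to the pairs with $v\in\Sigma$. A \emph{test form} is a smooth compactly supported field $q$ of quadratic forms on the bundle $\fc\to\Sigma$, regarded as a function of flat pairs.

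\emph{Step 1: $\int X^2q\,d\mu_\Sigma=0$ for every test form.} In the singular case take $a$ supported near $\Sigma$, with vanishing $1$-jet along $\Sigma$ and with vertical Hessian $q$ on the normal spaces $\fc_v$. Since $X$ and $H$ are tangent to $\Sigma$, we have $La=X^2q$ there.

In the regular case $q$ is a function of $v$. We may assume that it is supported in a relatively compact product chart $(x,\theta,z)$. Here $z$ labels a flat disc of radius less than $r$ together with a Weyl chamber of directions, $x$ is a point of this disc, and $\theta$ is the direction within the chamber. Let $T_z$ be the compact set of those $\theta$ for which $(x,\theta,z)$ occurs in $\mathcal B$ for some $x$ in the closed disc.

The set $T_z$ is nowhere dense. Otherwise, for an interval of directions, the forward (or the backward) ray from some point of the disc stays in $U$. The parallel rays from the centre stay within distance $r$ of $U$, and so they sweep out an infinite flat sector. This sector contains parallel rays at distance greater than $D$, contrary to $\mathbf H_p$.

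Thus for $\eta>0$ we can cover $T_z$ by finitely many open intervals of length less than $\eta$ with disjoint closures. Choose a smooth function $\kappa(\theta)$ equal to $\frac12(\theta-\theta_j)^2$ on the interval with midpoint $\theta_j$. The same intervals cover $T_{z'}$ for $z'$ near $z$. Gluing with a partition of unity in $z$, which is not differentiated by $L$, we get $a=q\sum_i\zeta_i(z)\kappa_i(\theta)$ with $La=X^2q+O(\eta)$ on $\mathcal B$. Let $\eta\to0$.

\emph{Step 2: invariance.} Multiply $X$ by a compactly supported function on $W$ which equals $1$ near $U$. The resulting flow $\Phi_t$ on flat pairs is complete and preserves the class of test forms. By Step 1 the bounded function $t\mapsto\int q\circ\Phi_t\,d\mu_\Sigma$ is affine, hence constant. So $\int Xq\,d\mu_\Sigma=0$. Moreover, the support $\mathcal S\subset\Sigma$ of the projection of $\mu_\Sigma$ is invariant, so it consists of vectors whose entire geodesics lie in $U$. For $a\in C_c^\infty(\Sigma)$, extended to a small neighbourhood of $\Sigma$, the functions $XV^2a$ and $HVa$ are test forms. Therefore
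\begin{equation}\label{e:H2}
\int H^2a\,d\mu_\Sigma=0 .
\end{equation}

\emph{Step 3: a maximum principle.} The manifold $\Sigma$ is foliated by the sets of parallel translates of $v$ along $\exp\fc_v$, and $H^2$ is the Hessian along the leaves. Let $v\in\mathcal S$, and let $\psi$ have positive definite Hessian on the closed $r$-ball about $v$ in its leaf. We claim that $\psi(v')\ge\psi(v)$ for some $v'\in\mathcal S$ on the boundary sphere.

If not, then $\psi<b<\psi(v)$ on the part of $\mathcal S$ in this sphere, for some $b$. Extend $\psi$ to a foliated chart. On nearby plaques the Hessian remains positive, and $\psi<b$ at the points of $\mathcal S$ near the sphere. Let $\kappa$ be smooth and convex, zero on $(-\infty,b]$ and positive on $(b,\infty)$. Multiply $\kappa\circ\psi$ by a transversal bump function and cut it off near the sphere. We get a function $a$ with $H^2a\ge0$ on $\mathcal S$ and $H^2a>0$ at $v$, contrary to \eqref{e:H2}.

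Now work in $\widetilde W$, start from some $v_0\in\mathcal S$, and let $d$ denote the distance between the images of the foot points in $Y$. For small $r$ the claim applies at $v_j$ to $\psi=d(v_0,\cdot)^2-\frac12d(v_j,\cdot)^2$. It gives $v_{j+1}\in\mathcal S$ with $d(v_0,v_{j+1})^2\ge d(v_0,v_j)^2+r^2/2$. Consecutive geodesics $\gamma_{v_j}$ bound flat strips of width $r$ in $\widetilde W$. The images of $\gamma_{v_0}$ and $\gamma_{v_j}$ in $Y$ are parallel lines at distance $d(v_0,v_j)\to\infty$. This contradicts $\mathbf H_p$.
\end{proof}

\subsection{Escaping directions.}

\begin{proof}[Proof of Theorem \ref{t:pert}]
Every $v\in\cN$ lies inside a flow box $\Delta\times[t_-,t_+]\subset\cN$ of the geodesic flow whose two ends lie over $W\setminus U$. We take the box so thin that it is disjoint from its image under $v\mapsto-v$. Integrating in $t$ and cutting off near the ends, and using a partition of unity, we obtain:
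\begin{equation}\label{e:solve}
\text{every }\psi\in C_c^\infty(\cN)\text{ coincides over $U$ with $X^2b$ for some }b\in C_c^\infty(\cN).
\end{equation}

By Lemma \ref{l:dual}, the pairs in $\mathcal Z$ with $La_0\le0$ project to a compact subset of $\cN$. Cover it by finitely many boxes. On the $j$-th box let $A_j$ be $t^2$ times a bump function on $\Delta$, cut off near the ends, and extend $A_j$ to an odd function on $SW$. Then $X^3A_j=0$ over $U$. Put $\lambda=\frac3{32}\sum_j(X^2A_j)^2$. If the bump functions are large enough, then by Lemma \ref{l:first} the form
\begin{equation}\label{e:J}
J=\cR'(a_0)-\lambda\,w_v\otimes w_v\quad\text{satisfies}\quad J(w,w)<0\ \text{ on }\mathcal Z .
\end{equation}

Put $A(v,\tau)=\sum_jA_j(v)\sin j\tau$. On functions which are homogeneous of degree one, $V^2=\partial_\theta^2+1$ at regular unit vectors, where $\partial_\theta$ is the derivative along $w_v$ in the sphere. Define trigonometric polynomials in $\tau$ with mean zero by
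\[
f_1=0,\qquad \partial_\tau^2f_2=A,\qquad \partial_\tau^2f_{l+2}=-2\partial_\tau\partial_\theta f_{l+1}-(\partial_\theta^2+1)f_l .
\]
Put $f=\sum_{l=2}^9N^{-l}f_l(v,N\theta)$ and $a_1=Xf$. Then $V^2f=A(v,N\theta)+O(N^{-8})$, together with horizontal derivatives. The function $a_1$ is even and has the form required in Lemma \ref{l:osc}, with $\alpha_{\tau\tau}=XA$. Hence Lemmas \ref{l:first} and \ref{l:osc} give, over $U$,
\begin{equation}\label{e:a1}
\cR'(a_1)(w_v,w_v)=O(N^{-8}),\quad \cR'(a_1)=O(N^{-1}),\quad \cR''(a_1)=\Psi\,w_v\otimes w_v+O(N^{-1}),
\end{equation}
and the mean of $\Psi$ is $-\lambda$. Apply \eqref{e:solve} to the finitely many Fourier coefficients of $\Psi+\lambda$ and symmetrise. We get $\hat\alpha(v,\tau)$, even in $v$, with $\frac14X^2\hat\alpha_{\tau\tau}=\Psi+\lambda$ over $U$. Put
\[
a_2=N^{-2}\hat\alpha(v,N\theta),\qquad \varepsilon=N^{-7},\qquad F_N^2=g+\varepsilon a_1+\varepsilon^2(a_0+a_2).
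\]
The $C^4$-norms of $a_1$ and $a_2$ are $O(N^2)$, so $\|F_N^2-g\|_{C^4}=O(N^{-5})$. In Taylor's formula the cubic remainder is $O(N^{-15})=o(\varepsilon^2)$, and the quadratic terms involving $a_0+a_2$ are $O(\varepsilon^3N^4)=o(\varepsilon^2)$. Thus over $U$ the curvature form of $F_N$ is
\[
\cR_0+\varepsilon\cR'(a_1)+\varepsilon^2J+o(\varepsilon^2).
\]
The functions $a_1$ are supported in a fixed compact set of regular vectors. There $\cR_0(z,z)\le-c_1|z'|^2$, where $c_1>0$ and $z'$ is the component of the unit vector $z\perp v$ orthogonal to $w_v$. By \eqref{e:a1},
\[
|\varepsilon\cR'(a_1)(z,z)|\le O(\varepsilon/N)|z'|+o(\varepsilon^2)\le-\tfrac12\cR_0(z,z)+o(\varepsilon^2).
\]
So the curvature form is at most $\frac12\cR_0+\varepsilon^2J+o(\varepsilon^2)$. Here $\cR_0\le0$ vanishes exactly on $\mathcal Z$, and $J$ does not depend on $N$. By \eqref{e:J} and compactness, $K_{F_N}\le-c\varepsilon^2$ over $U$.
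\end{proof}

\subsection{A random walk at the spectral threshold.}

Let $\mathcal T$ be the group of the $24$ Hurwitz unit quaternions, and let $\mathcal O=\{\frac12(-1\pm\mathbf i\pm\mathbf j\pm\mathbf k)\}$ be the set of its elements of order three. Put $G=\mathcal T^n$. For $\sigma\in\mathcal O^n$ let $E_\sigma$ be the orthogonal projection in $\ell^2(\Z_3\times G)$ which averages over the cosets $(j,u)\langle(1,\sigma)\rangle$. The next lemma is a variant of the Alon--Roichman argument \cite{AR}.

\begin{lem}\label{l:walk}
For large $n$ and $m=n^5$ there are $\sigma_1,\dots,\sigma_m\in\mathcal O^n$ and positive weights $p_i$ with sum $1$ such that:
\begin{enumerate}
\item $\sum_ip_iE_{\sigma_i}\le\frac12$ on the functions with mean zero;
\item $\sigma_{i_1}^{\pm1}\cdots\sigma_{i_l}^{\pm1}\ne1$ if $2\le l\le4$ and cyclically consecutive indices are distinct.
\end{enumerate}
\end{lem}
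\begin{proof}
Choose the $\sigma_i$ independently and uniformly. We show that everything holds with probability tending to $1$.

No word in (2) is identically $1$ on $\mathcal O$. This is clear if some letter occurs once. Otherwise the word is $a^{e_1}b^{e_2}a^{e_3}b^{e_4}$. The substitutions $b=a^{\pm1}$ force $e_3=-e_1$ and $e_4=-e_2$, but $\mathcal O$ contains noncommuting elements. So (2) fails with probability $O(m^4(63/64)^n)$.

Let $\Phi$ be the vector formed by an orthonormal basis of the span of the real mean zero functions on $\mathcal O^n$ which depend on at most two coordinates. We may take $|\Phi|^2=O(n^2)$. Let $\bar\Phi$ and $S$ be the means of $\Phi(\sigma_i)$ and of $\Phi(\sigma_i)\Phi(\sigma_i)^T$. Then $\mathbf E|\bar\Phi|^2=O(n^{-3})$ and $\mathbf E\|S-I\|^2=O(n^{-1})$. Take $p_i$ proportional to $1-\langle S^{-1}\bar\Phi,\Phi(\sigma_i)\rangle$. Then $p_i=(1+o(1))/m$ and $\sum p_i\Phi(\sigma_i)=0$. Thus, with these weights, any two coordinates are \emph{exactly} uniformly distributed on $\mathcal O^2$.

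In an irreducible representation of $\mathcal T$ the average over $\mathcal O$ is a scalar. It is $-\frac12$ for the two nontrivial characters and for the standard two-dimensional representation, $\frac14$ for the two twists of the latter, and $0$ for the three-dimensional one. Consider a nontrivial irreducible representation $\chi\otimes\pi_1\otimes\dots\otimes\pi_n$ of $\Z_3\times G$ in which $s$ of the $\pi_l$ are nontrivial. On it the expectation of $E_\sigma$ is $(1+2\,\mathrm{Re}\,z)/3$, where $z$ is $\chi(1)$ times a product of $s$ of the above scalars.

If $s\le2$, then $\mathrm{Re}\,z\le\frac14$ and $\sum p_iE_{\sigma_i}$ equals this expectation, which is at most $\frac12$. If $s\ge3$, the expectation is at most $\frac5{12}$. By the matrix Hoeffding inequality \cite[Theorem 1.3]{Tr}, the mean of $m$ independent projections in dimension $d$ exceeds its expectation by more than $\eta$ with probability at most $d\,e^{-m\eta^2/8}$. Here $d\le3\cdot24^n$. Taking $\eta=\frac1{24}$, we get $\sum p_iE_{\sigma_i}\le\frac{11}{24}+o(1)$ on all these representations.
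\end{proof}

\subsection{The group and the Riemannian obstruction.}

Let $\mathcal G$ be the graph with two vertices $\mathsf x,\mathsf y$ and with one edge from $\mathsf x$ to $\mathsf y$ for each element of $\Z_3\times G$. For every $i$ and every coset $u\langle\sigma_i\rangle\subset G$, with a fixed representative $u$, take a complete bipartite graph $K_{3,3}$ with vertices $x_s,y_t$, where $s,t\in\Z_3$. Map it to $\mathcal G$ by sending the edge $x_{l-j}y_{l+j}$ to $(j,u\sigma_i^l)$, and attach the cone over it. We call these cones \emph{cells}. Denote the resulting complex of triangles by $C$ and put $\Gamma=\pi_1(C)$.

The three edges at a corner $x_s$ form a coset of $\langle(1,\sigma_i)\rangle$, and each coset occurs exactly once. The same holds at the corners $y_t$ after the substitution $j\mapsto-j$. By Lemma \ref{l:walk}(2) the links of $\mathsf x$ and $\mathsf y$ have girth at least $10$. The links of the cone points have girth $4$. Hyperbolic triangles with angles $\frac\pi5,\frac\pi5,\frac\pi2$ therefore make $C$ locally CAT($-1$), see \cite[Chapter II.5]{BH}. So $C$ is aspherical, its universal cover $\widetilde C$ is simplicial, and $\Gamma$ is torsion-free and hyperbolic. The Euler characteristic of $C$ is $2+(\frac{4m}3-3)|G|>1$, so $\Gamma$ is not free.

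\begin{prp}\label{p:obs}
The group $\Gamma$ does not embed in the fundamental group of a closed Riemannian manifold $M_0$ of negative curvature.
\end{prp}
\begin{proof}
Suppose a map $C\to M_0$ is injective on $\pi_1$. In the homotopy class of its restriction to $\mathcal G$, minimise the sum $\mathcal E$ of the squared lengths of the edges. A minimiser exists by the Arzel\`a--Ascoli theorem. Its edges are geodesics parametrised by $[0,1]$, and their initial vectors $e(j,u)$ at the image of $\mathsf x$ have sum zero. By Lemma \ref{l:walk}(1),
\begin{equation}\label{e:gap}
\sum_ip_i\|e-E_{\sigma_i}e\|^2\ge\tfrac12\|e\|^2=\tfrac12\mathcal E .
\end{equation}
The same holds at $\mathsf y$.

Lift the graph $K_{3,3}$ of a cell to the universal cover of $M_0$, and let $z$ be the barycentre of $y_0,y_1,y_2$. The maps $\log_p=\exp_p^{-1}$ are $1$-Lipschitz and $\sum_t\log_zy_t=0$. Hence
\begin{equation}\label{e:cell}
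\sum_{s,t}d(x_s,y_t)^2\ge\sum_{s,t}|\log_zx_s-\log_zy_t|^2=3\sum_sd(x_s,z)^2+3\sum_td(y_t,z)^2 .
\end{equation}
Call the sum of the squared deviations of the three edge vectors at a corner from their mean the \emph{variance} of this corner. The variance of $x_s$ is at most $\sum_t|\log_{x_s}y_t-\log_{x_s}z|^2\le\sum_td(y_t,z)^2$, and symmetrically for $y_t$. So the six variances add up to at most the right-hand side of \eqref{e:cell}.

Multiply by $p_i$ and sum over all cells. For each $i$ every edge lies in exactly one cell, so the left-hand sides of \eqref{e:cell} give $\mathcal E$. By \eqref{e:gap} the variances give at least $\frac12\mathcal E+\frac12\mathcal E$. Hence \eqref{e:cell} is an equality for every cell.

In negative curvature this means that each triple $z,x_s,y_t$ lies on a geodesic. So our map extends to $C$ with image in a finite union of geodesic segments, which is a finite graph. The embedding of $\Gamma$ factors through a free group, a contradiction.
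\end{proof}

\subsection{Thickening the complex.}

Let $k\ge4n$. Identify $\R^2$ with $\mathbb C$, embed $\mathbb H^n$ in $\R^k$, and put $\omega=e^{2\pi\mathrm i/3}$. Make every triangle of $\widetilde C$ a Euclidean isosceles right triangle, with the right angle at the cone point and with hypotenuse $R$.

\begin{lem}\label{l:dev}
There are a homomorphism $\Gamma\to SO_0(2,k)$ and an equivariant map $f\colon\widetilde C\to Y$ which is isometric on every triangle. There is $\Lambda\ge1$, independent of $R$, such that
\begin{equation}\label{e:lip}
d(x,x')\le\Lambda\, d(fx,fx')\quad\text{whenever}\quad d(x,x')\le R/\Lambda .
\end{equation}
\end{lem}
\begin{proof}
To the edge $(j,u)$ assign the unit vector $Z(j,u)\in\mathfrak p$ given by $\zeta\mapsto\langle\zeta,\omega^j\rangle u/\sqrt n$. For the cell of $u\langle\sigma_i\rangle$ there is a real linear isometry $\phi\colon\mathbb C\to\mathbb H^n$ with $\phi(\omega^l)=u\sigma_i^l/\sqrt n$. Put $Z_s^+(\zeta)=\frac12\phi(\omega^s\zeta)$ and $Z_t^-(\zeta)=\frac12\phi(\omega^t\bar\zeta)$. These two vectors are orthogonal and have equal length. They commute, because the product of a rotation and a reflection of the plane is symmetric. Moreover
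\[
Z(j,u\sigma_i^l)=Z^+_{l-j}+Z^-_{l+j}.
\]
Assign $Z_s^+$ to the edge from $x_s$ to the cone point, and $Z_t^-$ to the edge from the cone point to $y_t$. The elements $\exp(RZ)$ then form a $1$-cocycle on $C$ with values in $SO_0(2,k)$. Its holonomy is our homomorphism. The products along edge paths, applied to $o$, send the vertices of each triangle to those of a congruent flat triangle. This defines $f$.

On the star of a vertex, $f$ is the exponential map composed with a map to $\mathfrak p$ which is linear on each triangle. We check that the latter is injective. At a cone point it has the form $-bZ_s^++b'Z_t^-$ with $b,b'\ge0$. This determines both summands, since complex linear and antilinear maps of $\mathbb C$ are complementary. At a lift of $\mathsf x$ it has the form $bZ(j,u)+b'Z_s^+$, with singular values $b+b'/2$ and $b'/2$. So we recover $b$ and $b'$. If $b>0$, the top singular part gives $Z(j,u)$ and hence the edge $(j,u)$. If $b'>0$, we then get $Z_s^+$, whose values at $1,\omega,\omega^2$ determine the corner. The case of $\mathsf y$ is symmetric.

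A piecewise linear embedding of a compact polyhedron is bi-Lipschitz, with a constant which is invariant under scaling. The exponential map does not decrease distances. Finally, points at distance at most $R/\Lambda$ lie in a common star if $\Lambda$ is large.
\end{proof}

\begin{prp}\label{p:thick}
There are a $Y$-manifold $W\supset C$ satisfying $\mathbf H_p$ and a continuous function $h\colon W\to\R\cup\{+\infty\}$ with the following properties.
\begin{enumerate}
\item The set $U=\{h\le1\}$ is compact, and $h<0$ on $C$.
\item Near the shell $\{0\le h\le1\}$ the function $h$ is smooth and has no critical points. There is $c_2>0$ such that for all tangent $2$-planes $\Pi$ over the shell
\begin{equation}\label{e:shell}
\tr_\Pi\Hess h+|\pr_\Pi\nabla h|^2-K_g(\Pi)\ge c_2,\qquad \tr_\Pi\Hess h+|\nabla h|^2\ge c_2 .
\end{equation}
\item The sets $U$ and $\partial U$ are connected, and the inclusions induce isomorphisms $\Gamma\cong\pi_1(U)\cong\pi_1(\partial U)$.
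\end{enumerate}
\end{prp}

Condition \eqref{e:shell} is a version of $2$-plurisubharmonicity \cite{HL} in which the ambient curvature is allowed to help.

\begin{proof}
Enlarge $\Lambda$ so that nontrivial elements of $\Gamma$ move all points by more than $R/\Lambda$, and so that the following holds for every ball $B(x,\ell)\subset\widetilde C$ with $\ell\le R/\Lambda$. Its area lies between $\ell^2/\Lambda$ and $\Lambda\ell^2$, and all triangles meeting it have a common point in $B(x,\Lambda\ell)$. To find this point, discard those barycentric coordinates of $x$ which vanish somewhere in the ball and normalise the others. Let $\rho$ be large and put $R=30\Lambda^2\rho$.

\emph{Step 1: the manifold.} On the set of $(y,x)\in Y\times\widetilde C$ with $d(y,fx)<3\rho$, put $(y,x)\sim(y,x')$ if $d(x,x')\le6\Lambda\rho$. By \eqref{e:lip} this is an equivalence relation. The quotient $\widetilde W$ is covered by copies of the balls $B(fx,3\rho)\subset Y$, and two of them are either disjoint or glued along their whole intersection. So $\widetilde W$ is a Hausdorff manifold with a local isometry to $Y$. It contains $\widetilde C$, and $\Gamma$ acts on it freely and properly. Put $W=\widetilde W/\Gamma$.

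For $p\in\widetilde W$ with image $y\in Y$, let $I_p\subset\widetilde C$ be the set of all $x$ with $p=[y,x]$. It has diameter at most $6\Lambda\rho$. Choose $\pi(p)\in I_p$. Along a path of length at most $1$ starting at $p$, the distance of $\pi$ from $\pi(p)$ has jumps of size at most $12\Lambda\rho$. By \eqref{e:lip} it omits the interval $(7\Lambda\rho,30\Lambda\rho]$. So $\pi$ is coarsely Lipschitz. Since $f$ is $1$-Lipschitz and $d(y,f\pi(p))<3\rho$, the map $\pi$ sends geodesics to uniform quasigeodesics. In the hyperbolic space $\widetilde C$, asymptotic uniform quasigeodesic rays come uniformly close \cite[Chapter III.H]{BH}. This proves $\mathbf H_p$.

\emph{Step 2: an outward direction.} For $x\in I_p$ put $d_x=d(y,fx)$, and let $\delta(p)=\min d_x$. Let $z$ be a common point of the triangles meeting $I_p$, chosen as above, and let $\xi=-\log_yfz$. Then $|\xi|\le15\Lambda^2\rho$ and $\ell:=d(x,z)\le12\Lambda^2\rho$. The image of the segment $[x,z]$ is a geodesic at distance at least $\delta$ from $y$, since those of its points which are closer than $3\rho$ come from $I_p$. The CAT(0) inequality gives $\delta^2\le(1-s)d_x^2+s|\xi|^2-s(1-s)\ell^2$. Also $2d_x\langle\xi,\nabla d_x\rangle\ge|\xi|^2+d_x^2-\ell^2$, as $\log_y$ is $1$-Lipschitz. Hence
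\begin{equation}\label{e:out}
d_x\langle\xi,\nabla d_x\rangle\ge d_x^2-\frac{d_x^2-\delta^2}{2s}-\frac{s\ell^2}2\qquad\text{for all }s\in(0,1].
\end{equation}

\emph{Step 3: the use of the rank.} Put $c_0=1/(20\Lambda^2)$. There is $c_3>0$ such that every plane $\Pi\subset\mathfrak p$ and every random unit vector $\nu\in\mathfrak p$ with $|\mathbf E\nu|\ge c_0$ satisfy
\begin{equation}\label{e:rank}
\mathbf E\tr_\Pi\sqrt{-R_\nu}+|\pr_\Pi\mathbf E\nu|^2-K_g(\Pi)\ge c_3 .
\end{equation}
By compactness it suffices to see that the three nonnegative terms cannot vanish together. If they did, $\Pi$ would be flat and $\nu$ would commute with it almost surely. Then $\nu\in\Pi$, and $\pr_\Pi\mathbf E\nu=\mathbf E\nu\ne0$.

\emph{Step 4: the function.} Fix $\beta=\min\{c_3,c_0^2\}/2$. Put $\vartheta(s)=1/(2-s)$ for $s<2$ and $\vartheta(s)=+\infty$ for $s\ge2$, and define
\[
h(p)=-\rho-\frac1\beta\log\int_{I_p}e^{-\beta\rho\,\vartheta(d_x/\rho)}\,dx .
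\]
This function is $\Gamma$-invariant, smooth on $\{0<\delta<2\rho\}$ and infinite on $\{\delta\ge2\rho\}$. The area bounds give
\[
\rho\,\vartheta(\delta/\rho)-O(\log\rho)\le h+\rho\le\rho\,\vartheta((\delta+1)/\rho)+O(1).
\]
This proves (1) and shows that $\delta=(1+o(1))\rho$ on the shell, uniformly as $\rho\to\infty$.

For $p$ in the shell, let $\mathbf E$ be the expectation with respect to the normalised integrand. The integral is at least $e^{-\beta(\rho+1)}$, and $I_p$ has area $O(\rho^2)$. So for each fixed $\eta>0$ the set $\{d_x\ge(1+\eta)\rho\}$ contributes $o(1)$ to $\mathbf E(1+\vartheta'^2)$, where $\vartheta'=\vartheta'(d_x/\rho)$. Hence $d_x/\rho\to1$ in probability and $\mathbf E(\vartheta'-1)^2\to0$.

Put $\nu=\nabla d_x$. By \eqref{e:out}, with $s$ tending to $0$ slowly, $\langle\xi,\mathbf E\nu\rangle\ge(1-o(1))\rho$. Thus $|\mathbf E\nu|\ge c_0$. In a symmetric space of nonpositive curvature $\Hess d_x\ge\sqrt{-R_\nu}$. Since $\vartheta''\ge0$, differentiation gives
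\begin{align*}
\nabla h&=\mathbf E(\vartheta'\nu)=\mathbf E\nu+o(1),\\
\tr_\Pi\Hess h&\ge\mathbf E(\vartheta'\tr_\Pi\Hess d_x)-\beta\,\mathbf E\vartheta'^2\ge\mathbf E\tr_\Pi\sqrt{-R_\nu}-\beta-o(1).
\end{align*}
For large $\rho$, statement (2) follows from \eqref{e:rank} and the choice of $\beta$.

\emph{Step 5: topology.} We argue as in the critical point theory of distance functions. If $d_x=\delta>0$, then \eqref{e:out} gives $\langle\xi,\nabla d_x\rangle>0$. On the shell also $\langle\xi,\nabla h\rangle>0$. A partition of unity yields a smooth vector field on $U\setminus C$ which points outward along $\partial U$ and increases $\delta$ at a locally uniform positive rate. Its forward flow is a deformation retraction of $U\setminus C$ onto $\partial U$. Its backward flow moves every compact subset into any given neighbourhood of the polyhedron $C$. Since $C$ has codimension at least three, $U$ and $\partial U$ are connected, $\pi_1(\partial U)\cong\pi_1(U)$, and $\Gamma\to\pi_1(U)$ is onto. It is injective because the covering $\widetilde W\to W$ restricts to the universal covering of $C$.
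\end{proof}

\subsection{The closed manifold.}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose a smooth function $\chi$ on $(-\infty,1)$ which vanishes on $(-\infty,0]$, equals $e^{-1/s}$ for small $s>0$, equals $\mathrm{const}-\log(1-s)$ near $1$, and satisfies $\chi''\ge\chi'>0$ on $(0,1)$. Put $\varphi=\chi\circ h$ and $\hat g=e^{2\varphi}g$ on the interior of $U$. Then
\begin{equation}\label{e:conf}
e^{2\varphi}K_{\hat g}(\Pi)=K_g(\Pi)-\chi'\tr_\Pi\Hess h-\chi''|\pr_\Pi\nabla h|^2-\chi'^2|\pr_{\Pi^\perp}\nabla h|^2 .
\end{equation}
For $h>0$ this is at most $-c_2\chi'$: use the first inequality in \eqref{e:shell} if $\chi'\le1$, and the second if $\chi'\ge1$.

Fix a metric $g_B$ on $B=\partial U$ and a collar with the coordinate $\varrho=1-h=e^{-t}$. Both $\hat g$ and $dt^2+\sinh^2(t)g_B$ have the form $\varrho^{-2}\bar g$, where $\bar g$ is a smooth metric up to $B$. Interpolate between them on $T\le t\le2T$ with a cut-off function of $t/T$. In coordinates rescaled by $\varrho$, the first two derivatives of the interpolated $\bar g$ tend to $0$ as $T\to\infty$. So the curvature on $\{t\ge T\}$ is $-|d\varrho|^2_{\bar g}+o(1)$, which is negative for large $T$.

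By Proposition \ref{p:thick}(3), the group $\pi_1(B)\cong\Gamma$ is torsion-free and hyperbolic. Hence Theorem \ref{t:ont} applies with $t_*=2T$. Gluing along the collar, we get a closed connected manifold $M$ of dimension $2k$ with a Riemannian metric, again denoted by $\hat g$. It has nonpositive curvature, and negative curvature outside $\{h\le0\}$. The truncated copy of $U$ has convex boundary, so it is $\pi_1$-injective \cite[Proposition II.4.14]{BH}. Thus $\Gamma\subset\pi_1(M)$, and Proposition \ref{p:obs} gives the second statement.

Now take $F_N$ from Theorem \ref{t:pert}. Fix a small $s_0>0$ such that $\chi=e^{-1/s}$ and $\chi'\le\frac12$ on $(0,s_0]$. Our Finsler metric is $e^\varphi F_N$ on $\{h\le s_0\}$ and $\sqrt{\hat g}$ outside $\{h\le2s_0\}$. In between we interpolate with a fixed cut-off function. There $K_{\hat g}$ is bounded away from $0$, so the flag curvature is negative for large $N$. On $\{h\le0\}$ it is negative by Theorem \ref{t:pert}.

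It remains to consider $0<h\le s_0$. The difference $e^{2\varphi}K_{e^\varphi F}-K_F$ is a smooth function of the $4$-jet of $F^2$ and of $(d\varphi,\Hess\varphi)$, and it vanishes when the latter pair does. Here $|d\varphi|+|\Hess\varphi|=O(\chi'')$. So the values of this difference for $F_N$ and for $\sqrt g$ agree up to $O(N^{-5})\chi''$. By \eqref{e:conf} and \eqref{e:shell} its value for $\sqrt g$ is at most $-\chi'(c_2+K_g)$, and $K_g=K_{F_N}+O(N^{-5})$. Therefore
\[
e^{2\varphi}K_{e^\varphi F_N}\le(1-\chi')K_{F_N}-c_2\chi'+O(N^{-5})\chi''\le-\tfrac c2N^{-14}-c_2\chi'+O(N^{-5})\chi'' .
\]
If $h\ge1/N$, then $\chi''\le N^2\chi'$. If $h\le1/N$, then $\chi''\le N^4e^{-N}$. In both cases the right-hand side is negative for large $N$. Since $k\ge4n$ was arbitrary, the theorem is proved.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AZ} H.\ Akbar-Zadeh, Sur les espaces de Finsler \`a courbures sectionnelles constantes, Acad.\ Roy.\ Belg.\ Bull.\ Cl.\ Sci.\ 74 (1988).
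\bibitem{AR} N.\ Alon, Y.\ Roichman, Random Cayley graphs and expanders, Random Structures Algorithms 5 (1994).
\bibitem{BS} W.\ Ballmann, J.\ \'Swi\c{a}tkowski, On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes, Geom.\ Funct.\ Anal.\ 7 (1997).
\bibitem{BLR} A.\ Bartels, W.\ L\"uck, H.\ Reich, The $K$-theoretic Farrell--Jones conjecture for hyperbolic groups, Invent.\ Math.\ 172 (2008).
\bibitem{Be} I.\ Belegradek, An assortment of negatively curved ends, J.\ Topol.\ Anal.\ 5 (2013), arXiv:1212.3828.
\bibitem{Ben} Y.\ Benoist, Convexes divisibles I, in: Algebraic groups and arithmetic, Tata Inst.\ Fund.\ Res., 2004.
\bibitem{BH} M.\ Bridson, A.\ Haefliger, Metric spaces of non-positive curvature, Springer, 1999.
\bibitem{DJL} M.\ Davis, T.\ Januszkiewicz, J.-F.\ Lafont, 4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings, Duke Math.\ J.\ 161 (2012).
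\bibitem{Eg} D.\ Egloff, Uniform Finsler Hadamard manifolds, Ann.\ Inst.\ H.\ Poincar\'e Phys.\ Th\'eor.\ 66 (1997).
\bibitem{Fo} P.\ Foulon, Estimation de l'entropie des syst\`emes lagrangiens sans points conjugu\'es, Ann.\ Inst.\ H.\ Poincar\'e Phys.\ Th\'eor.\ 57 (1992).
\bibitem{Gr} M.\ Gromov, Random walk in random groups, Geom.\ Funct.\ Anal.\ 13 (2003).
\bibitem{He} S.\ Helgason, Differential geometry, Lie groups, and symmetric spaces, Academic Press, 1978.
\bibitem{IN} H.\ Izeki, S.\ Nayatani, Combinatorial harmonic maps and discrete-group actions on Hadamard spaces, Geom.\ Dedicata 114 (2005).
\bibitem{Ka} M.\ Kapovich, Convex projective structures on Gromov--Thurston manifolds, Geom.\ Topol.\ 11 (2007).
\bibitem{MT} V.\ S.\ Matveev, M.\ Troyanov, The Binet--Legendre metric in Finsler geometry, Geom.\ Topol.\ 16 (2012).
\bibitem{Na} J.\ Nash, $C^1$ isometric imbeddings, Ann.\ of Math.\ 60 (1954).
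\bibitem{NP} T.\ T.\ Nguyen Phan, Nonpositively curved manifolds containing a prescribed nonpositively curved hypersurface, Topology Proc.\ 42 (2013).
\bibitem{On} P.\ Ontaneda, Riemannian hyperbolization, Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ 131 (2020), 1--72. Section numbers refer to the long version, Pinched smooth hyperbolization, arXiv:1110.6374.
\bibitem{OA} OpenAI, A three-manifold without conjugate points and without a nonpositively curved metric, preprint, 2026, github.com/openai/math.
\bibitem{Sh} Z.\ Shen, Lectures on Finsler geometry, World Scientific, 2001.
\bibitem{Sz} Z.\ I.\ Szab\'o, Positive definite Berwald spaces, Tensor (N.S.) 35 (1981).
\bibitem{Tr} J.\ Tropp, User-friendly tail bounds for sums of random matrices, Found.\ Comput.\ Math.\ 12 (2012).
\bibitem{Wa} M.-T.\ Wang, A fixed point theorem of discrete group actions on Riemannian manifolds, J.\ Differential Geom.\ 50 (1998).
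\bibitem{Zu} A.\ \.Zuk, La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres, C.\ R.\ Acad.\ Sci.\ Paris 323 (1996).
\end{thebibliography}
\end{document}
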